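\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\TT}{\mathbf T}
\newcommand{\s}{\mathbf s}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\bx}{\boxtimes}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rphis}[5]{\,_{#1}\varphi_{#2}\!\left( \genfrac{.}{.}{0pt}{}{#3}{#4}\,;#5 \right)}

\begin{document}
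\title{Coupling coefficients for quantized compact Lie groups and the 3D index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Racah problem for the irreducible $*$-representations of the quantized function algebra of an arbitrary simply connected compact Lie group $K$. Every coupling coefficient is an explicit, absolutely convergent sum of products of Hahn-Exton $q$-Bessel functions. For the longest Weyl group element the coupling coefficients have full tetrahedral symmetry. From this we obtain, for every $K$, an invariant of cusped hyperbolic $3$-manifolds. It is a power series in $q$ with integer coefficients that converges in the unit disc. For $K=\SU(2)$ and knot complements it is the 3D index of Dimofte, Gaiotto and Gukov.
\end{abstract}

\maketitle

\section{Introduction}

A three-fold tensor product can be decomposed in two ways. The matrix elements between the two decompositions, the coupling or Racah coefficients, are a main source of special functions and of identities between them. In this paper we determine these coefficients for the $*$-representations of the quantized function algebra $\A_q(K)$, where $K$ is any compact, connected, simply connected Lie group. We then use them to construct invariants of hyperbolic $3$-manifolds.

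For $K=\SU(2)$ Koornwinder \cite{Koo} decomposed the two-fold tensor product, and found Wall polynomials as Clebsch-Gordan coefficients. Groenevelt \cite{Gr1} computed coupling coefficients for several eigenbases and obtained a scheme of $q$-Bessel functions. For the standard basis the answer is the Hahn-Exton $q$-Bessel function; see also \cite{Gr2} for more tensor factors. For general $K$ the irreducible representations were classified by Soibelman \cite{Soi}. They are labeled by elements of the Weyl group and of the maximal torus, and the intertwiners between different models of one representation are well understood \cite{KOY}. Tensor products, however, have infinite multiplicities as soon as $K$ has a simple factor of rank at least two, and we know of no earlier formula for the coupling coefficients in that case.

Our first result, Theorem \ref{thm:Racah}, is such a formula, for all root systems and all Weyl group elements. A coupling coefficient is a sum over rectangular arrays of elements of the extended affine Weyl group, in which each cell contributes either $1$ or a Hahn-Exton $q$-Bessel function. Our second result, Theorem \ref{thm:symmetry}, says that for the longest Weyl group element the coupling coefficients are invariant under all symmetries of a tetrahedron.

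The third result concerns the 3D index, a $q$-series attached by Dimofte, Gaiotto and Gukov \cite{DGG} to an ideal triangulation of a $3$-manifold. Its building block, the tetrahedral index, is the Hahn-Exton $q$-Bessel function, see e.g.~\cite{Cel}. Garoufalidis \cite{Gar} determined when the series converges, and Garoufalidis, Hodgson, Rubinstein and Segerman \cite{GHRS} turned it into an invariant of cusped hyperbolic $3$-manifolds; see also \cite{GK}, \cite{FKB}, \cite{GV}. All of this concerns the root system $A_1$. For $A_n$ an extension was proposed in the physics literature \cite{DGGo}. In Theorem \ref{thm:index} and Corollary \ref{cor:invariant} we construct the invariant for every root system, including the exceptional ones. We treat zero peripheral charge only. As in \cite{GHRS}, we prove invariance under local moves and then appeal to the Epstein--Penner decomposition. We do not prove that any two triangulations for which the series converges give the same value.

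Several ideas are borrowed. The three cases in Lemma \ref{lem:cell} are those that occur for double inductive weaves in \cite{CGGLSS}. Theorem \ref{thm:Racah} is a counterpart of the factorizations into cluster mutations in \cite{FG}, \cite{GS}, \cite{Ip}. The state sum is modeled on that of Turaev and Viro \cite{TV}. No results from these papers are used in the proofs.

In Section \ref{sec:prelim} we recall the representations of $\A_q(K)$ and put them in a graded form that avoids direct integrals. Section \ref{sec:CG} gives the Clebsch-Gordan coefficients, and Section \ref{sec:Racah} the coupling coefficients. Their symmetries are derived in Section \ref{sec:symmetry}, and the 3D index is constructed in Section \ref{sec:index}. The estimate that makes it converge is proved in the appendix.

\medskip\noindent
\textbf{Notation.}
We write $\N=\{0,1,2,\ldots\}$, and $0<q<1$ unless stated otherwise. For $q$-series we follow \cite{GR}. The root system of $K$ has simple roots $\al_i$, simple reflections $s_i$, Weyl group $W$, weight lattice $P$ and root lattice $Q$. The longest element $w_0\in W$ has length $N$, and $\al_{i^*}=-w_0\al_i$. The inner product is scaled so that $d_i=\frac12(\al_i,\al_i)\in\{1,2,3\}$, and $q_i=q^{d_i}$. With $\rho$ and $\rho^\vee$ the half sums of the positive roots and coroots, we define a character of $P$ by
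\[
\phi(\mu)=e^{\pi \sqrt{-1}\,\langle\mu,\rho^\vee\rangle}q^{(\rho,\mu)},\qquad\text{so that}\qquad \phi(\al_i)=-q_i,\quad \phi(w_0\mu)=\phi(-\mu).
\]
The extended affine Weyl group $\widetilde W$ consists of the maps $x=t_\la w\colon\nu\mapsto\la+w\nu$ with $\la\in P$ and $w\in W$. We write $\bar x=w$ and $\la(x)=\la$.

\section{The quantized function algebra} \label{sec:prelim}

The Hopf $*$-algebra $\A_q=\A_q(K)$ is spanned by the matrix coefficients $u_{\xi,\eta}$ of the finite dimensional unitary type 1 representations of $U_q(\mathfrak g)$, where $\mathfrak g$ is the complexified Lie algebra of $K$. For weight vectors $\xi,\eta$ we call $(\wt\xi,\wt\eta)$ the weight of $u_{\xi,\eta}$. For each $i$ there is a restriction map onto $\A_{q_i}(\SU(2))$. The latter has generators $u_{11},u_{12},u_{21},u_{22}$, where the index $1$ refers to the highest weight vector. We obtain a $*$-representation $\pi_i$ of $\A_q$ on $\ell^2(\N)$ from
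\begin{equation} \label{eq:pi}
\begin{aligned}
u_{11}e_n&=\sqrt{1-q_i^{2n}}\,e_{n-1}, & u_{12}e_n&=-q_i^{n+1}e_n,\\
u_{21}e_n&=q_i^ne_n, & u_{22}e_n&=\sqrt{1-q_i^{2n+2}}\,e_{n+1}.
\end{aligned}
\end{equation}

\subsection{Irreducible representations}
Every element $t$ of the maximal torus defines a character $\chi_t$ of $\A_q$. The following is due to Soibelman \cite{Soi}; see also \cite[Chapter 3]{KoSo}.

\begin{thm} \label{thm:Soibelman}
Let $w=s_{i_1}\cdots s_{i_l}$ be reduced. Then $\pi_{i_1}\otimes\cdots\otimes\pi_{i_l}$ is irreducible, and its equivalence class $\pi_w$ depends only on $w$. The $\pi_w\otimes\chi_t$ form a complete list of inequivalent irreducible $*$-representations. For dominant $\la$, the matrix coefficient $u_{w\la,\la}$ between suitably normalized extremal vectors acts on $e_{n_1}\otimes\cdots\otimes e_{n_l}$ as multiplication by $q^{-(w\la,\be)}$, where
\[
\be=\sum_{k=1}^l n_k\,s_{i_1}\cdots s_{i_{k-1}}\al_{i_k}.
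\]
\end{thm}

We call $\be$ the \emph{degree} of this basis vector, and $e_0\otimes\cdots\otimes e_0$ the \emph{vacuum}. Intertwiners between the models for two reduced words preserve the degree. We identify all models by the unique unitary intertwiners that fix the vacuum, and denote the resulting space by $H_w$. Its part $H_w[\be]$ of degree $\be$ is finite dimensional. By \eqref{eq:pi}, an element of weight $(\mu,\nu)$ raises the degree by $w\nu-\mu$.

The $u_{\xi,\eta}$ with real $\xi,\eta$ act by real matrices, so the identifications above are real. All intertwiners below are real as well, and we work with real Hilbert spaces.

\begin{lemma} \label{lem:reverse}
Reversing the order of the tensor factors defines a unitary $H_w\to H_{w^{-1}}$ that does not depend on the reduced word.
\end{lemma}
\begin{proof}
For real weight vectors put $\vartheta(u_{\xi,\eta})=\phi(\wt\xi-\wt\eta)\,u_{\eta,\xi}$. This is an algebra automorphism that reverses the comultiplication. By \eqref{eq:pi} we have $\pi_i\vartheta=\pi_i$. Hence reversal carries an intertwiner between two models of $\pi_w$ to an intertwiner between the reversed models. It also fixes the vacuum.
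\end{proof}

\subsection{Graded representations}
A \emph{graded representation} is a $*$-representation on a space $\Pi=\bigoplus_{\mu,\nu\in P}\Pi(\mu,\nu)$ in which an element of weight $(\mu',\nu')$ maps $\Pi(\mu,\nu)$ into $\Pi(\mu+\mu',\nu+\nu')$. Intertwiners are required to preserve the grading. The usual tensor product of $\Pi$ and $\Pi'$ contains the graded representation
\[
(\Pi\bx\Pi')(\mu,\nu)=\bigoplus_{\ka\in P}\Pi(\mu,\ka)\otimes\Pi'(\ka,\nu).
\]
For $x\in\widetilde W$ we define $\Pi_x$ by
\[
\Pi_x(\mu,\nu)=H_{\bar x}[x\nu-\mu],
\]
where elements of fixed weight act between these components through $\pi_{\bar x}$. Without its grading $\Pi_x$ is the direct integral of the $\pi_{\bar x}\otimes\chi_t$ over the torus, written in the Fourier basis. Concatenation of words gives associative identifications
\begin{equation} \label{eq:reduced}
\Pi_x\bx\Pi_y=\Pi_{xy}\qquad\text{if}\quad \ell(\bar x\bar y)=\ell(\bar x)+\ell(\bar y).
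\end{equation}
In particular, tensoring with $\Pi_{t_\la}$ only shifts the grading. Lemma \ref{lem:reverse} identifies $\Pi_x(\mu,\nu)$ with $\Pi_{x^{-1}}(\nu,\mu)$.

\begin{lemma}
An intertwiner $\Pi_x\to\Pi_y$ is zero if $x\neq y$, and scalar if $x=y$.
\end{lemma}
\begin{proof}
If $\bar x\neq\bar y$ the two direct integrals are disjoint by Theorem \ref{thm:Soibelman}. Let $\bar x=\bar y=w$. An intertwiner commutes with the $u_{w\la,\la}^*u_{w\la,\la}$, so it preserves the degree. Hence it vanishes unless $x=y$. In that case it is scalar on each of the lines $\Pi_x(x\nu,\nu)$. The $u_{w\la,\la}$ and their adjoints permute these lines transitively, and the lines generate $\Pi_x$.
\end{proof}

So $\Hom(\Pi_x,\Pi)$ is a Hilbert space, with $A^*A'=\langle A,A'\rangle\,\mathrm{id}$.

\begin{remark}
The grading loses no information. The part of $\Pi_{w_1}\bx\cdots\bx\Pi_{w_k}$ with $\nu=0$ is $H_{w_1}\otimes\cdots\otimes H_{w_k}$. A decomposition into $\Pi_z$'s therefore gives an orthonormal eigenbasis for the ordinary tensor product, and the numbers $\langle A,A'\rangle$ are the inner products between two such bases. For $\SU(2)$ these are the eigenvectors of $u_{21}u_{21}^*$ from \cite{Koo}, \cite{Gr1}. The characters only add phase factors, since $\chi_t\otimes\pi_w\cong\pi_w\otimes\chi_{w^{-1}t}$ by a diagonal unitary.
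\end{remark}

\section{Clebsch-Gordan coefficients} \label{sec:CG}

\subsection{Wall polynomials}
For $m,n,r\in\N$ define
\begin{equation} \label{eq:S}
S(m,n,r)=q^{mn+mr+nr}\sqrt{\frac{(q^2;q^2)_\infty}{(q^2;q^2)_m(q^2;q^2)_n(q^2;q^2)_r}}\rphis{3}{2}{q^{-2m},q^{-2n},q^{-2r}}{0,0}{q^2,q^2}.
\end{equation}
This is a normalized Wall polynomial, and it is symmetric in $m,n,r$. Koornwinder's theorem \cite{Koo}, see also \cite[\S2.1]{Gr1} and, for the form \eqref{eq:S}, \cite{DC}, states that the vectors
\[
V_{r,p}=\sum_{n-m=p}(-q)^rS(m,n,r)\,e_m\otimes e_n,\qquad r\in\N,\ p\in\Z,
\]
form an orthonormal basis of $\ell^2(\N)\otimes\ell^2(\N)$, on which $\A_q(\SU(2))$ acts by
\[
u_{11}V_{r,p}=\sqrt{1-q^{2r}}\,V_{r-1,p},\qquad u_{21}V_{r,p}=q^r\,V_{r,p-1}.
\]

Let $\bar x=\bar y=s_i$ and replace $q$ by $q_i$. The space $(\Pi_x\bx\Pi_y)(\mu,\nu)$ is nonzero only if $\mu-xy\nu=p\al_i$ for some $p\in\Z$, and then it has the basis $\{V_{r,p}\}_{r\in\N}$. So $e_r\mapsto V_{r,p}$ defines isometric intertwiners
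\begin{equation} \label{eq:C}
C\colon\Pi_z\to\Pi_x\bx\Pi_y,\qquad z=t_{k\al_i}xys_i,\quad k\in\Z,
\end{equation}
and $\Pi_x\bx\Pi_y$ is the orthogonal sum of their ranges.

\subsection{Paths}
We say that $x\to y$ is a \emph{left $i$-step} if
\[
s_i\bar x>\bar x\ \text{ and }\ y=s_ix,\qquad\text{or}\qquad s_i\bar x<\bar x\ \text{ and }\ y=t_{k\al_i}x\ \text{ with }k\in\Z.
\]
It defines an isometry $\Pi_y\to\Pi_{s_i}\bx\Pi_x$. In the first case this is \eqref{eq:reduced}. In the second case we write $\Pi_x=\Pi_{s_i}\bx\Pi_{s_ix}$ and take $C\bx1$. Likewise a \emph{right $j$-step} is $x\to xs_j$ if $\bar xs_j>\bar x$, and $x\to xt_{k\al_j}$ otherwise. It defines an isometry into $\Pi_x\bx\Pi_{s_j}$, which is \eqref{eq:reduced} or $1\bx C$.

For a word $\mathbf i=(i_1,\ldots,i_n)$, a left $\mathbf i$-\emph{path} is a sequence $y_0\to\cdots\to y_n$ whose $k$th arrow is a left $i_k$-step. Right paths are defined in the same way. Composing the isometries along a path, we obtain the following from \eqref{eq:C} by induction.

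\begin{prop} \label{prop:CG}
Let $v=s_{i_n}\cdots s_{i_1}$ and $w=s_{j_1}\cdots s_{j_{n'}}$ be reduced, and let $x\in\widetilde W$. Then
\[
\Pi_v\bx\Pi_x=\bigoplus\Pi_{y_n},\qquad \Pi_x\bx\Pi_w=\bigoplus\Pi_{y_{n'}},
\]
where the first sum is over the left $\mathbf i$-paths starting at $x$, and the second over the right $\mathbf j$-paths starting at $x$.
\end{prop}

The formula for $C$ does not involve the translation parts of $x,y,z$. So if we move a translation from one tensor factor to the next, and change the corresponding point of a path by the same translation, the isometry of the path stays the same. In particular Proposition \ref{prop:CG} gives orthonormal bases for all spaces $\Hom(\Pi_z,\Pi_x\bx\Pi_y)$, one for each reduced word of $\bar x$ and one for each reduced word of $\bar y$. We call them left and right \emph{path bases}.

\section{Coupling coefficients for three-fold tensor products} \label{sec:Racah}

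\subsection{Hahn-Exton $q$-Bessel functions}
For $a,b\in\Z$ let
\begin{equation} \label{eq:J}
\begin{split}
J(a,b;q)&=q^{ab}\frac{(q^{2b+2};q^2)_\infty}{(q^2;q^2)_\infty}\rphis{1}{1}{0}{q^{2b+2}}{q^2,q^{2a+2}}\\
&=(q^2;q^2)_\infty\sum_{r\geq\max(0,-a,-b)}\frac{(-q)^r\,q^{(r+a)(r+b)+r(r+a)+r(r+b)}}{(q^2;q^2)_r(q^2;q^2)_{r+a}(q^2;q^2)_{r+b}}.
\end{split}
\end{equation}
This is the Hahn-Exton $q$-Bessel function of order $b$, argument $q^a$ and base $q^2$. The second equality is a limit case of Jackson's transformation \cite[(III.4)]{GR}. It shows that $J(a,b;q)\in\Z[[q]]$, with constant term $1$ if $\min(a,b)=0$ and $0$ otherwise. It also gives, for complex $|q|\leq q_0<1$,
\begin{equation} \label{eq:Jbound}
|J(a,b;q)|\leq c\,|q|^{|\min(a,b)|}\leq c\,|q|^{\max(0,-a,-b)},
\end{equation}
where $c$ depends only on $q_0$.

We call an infinite matrix over $\Z[[q]]$ \emph{tame} if it is a permutation matrix at $q=0$ and, for every $q_0<1$, the absolute sums of its rows and columns are uniformly bounded for $|q|\leq q_0$. Transposes and products of tame matrices are tame. Here and below we use Vitali's theorem: a sum of elements of $\Z[[q]]$ with locally bounded absolute sum converges locally uniformly, and so lies in $\Z[[q]]$.

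\subsection{Coupling coefficients}
We first take the outer two factors to be simple reflections.

\begin{lemma} \label{lem:cell}
Let $x\to y\to z$ be a left $i$-step followed by a right $j$-step, and let $x\to y'\to z$ be a right $j$-step followed by a left $i$-step. Let $A,A'\colon\Pi_z\to\Pi_{s_i}\bx\Pi_x\bx\Pi_{s_j}$ be their isometries. If $\bar x\al_j\neq-\al_i$, the tensor product is multiplicity free and $A=A'$. If $\bar x\al_j=-\al_i$, then $\langle A,A'\rangle=J(a,b;q_i)$ with
\begin{equation} \label{eq:ab}
a=-\tfrac12\langle\la(y)+\la(y'),\al_i^\vee\rangle,\qquad b=a+\tfrac12\langle\la(x)+\la(z),\al_i^\vee\rangle.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Case $\bar x\al_j\neq\pm\al_i$.} We can write $x=s_i^{\epsilon}x_0s_j^{\epsilon'}$ with $\epsilon,\epsilon'\in\{0,1\}$ and $\ell(s_i\bar x_0s_j)=\ell(\bar x_0)+2$. The tensor product equals
\[
(\Pi_{s_i}\bx\Pi_{s_i^\epsilon})\bx\Pi_{x_0}\bx(\Pi_{s_j^{\epsilon'}}\bx\Pi_{s_j}).
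\]
In either order, the left step acts in the first bracket and the right step in the second, so the steps commute. They are determined by $x$ and $z$, because $\al_i$ and $\bar x_0\al_j$ are linearly independent.

\emph{Case $\bar x\al_j=\al_i$.} Now $q_i=q_j$, $y=s_ix$, $y'=xs_j$ and $z=s_ixt_{k\al_j}$. Each $z$ occurs once, so $A$ and $A'$ are proportional. Choose $\nu\in P$ with $\langle\nu,\al_j^\vee\rangle=-k$. Then $z\nu=s_ixs_j\nu$, so the vacuum of $\Pi_z$ and the product of the three vacua both occur in the component $(z\nu,\nu)$. The matrix element between them is $S(0,0,0)\neq0$ for both $A$ and $A'$. Hence $A=A'$.

\emph{Case $\bar x\al_j=-\al_i$.} Write $\bar x=s_iw=ws_j$, so that $w\al_j=\al_i$. For every $\ka\in P$ we have
\[
\Pi_{t_\ka\bar x}\bx\Pi_{s_j}=\Pi_{t_\ka s_i}\bx\Pi_{s_i}\bx\Pi_w.
\]
By the previous case, applied to $w$, the isometry of a right $j$-step from $t_\ka\bar x$ equals $C\bx1$ on the right hand side. So all four steps leave the last factor $\Pi_w$ untouched, and we may assume $w=1$ and $i=j$.

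Number the weights in the three-fold product $\mu_1,\ldots,\mu_4$ from left to right. To the pairs $12,23,34,13,24,14$ belong the elements $x_{kl}=s_i,x,s_i,y,y',z$. The space $\Pi_{x_{kl}}(\mu_k,\mu_l)$ is spanned by $e_{n_{kl}}$, where
\begin{equation} \label{eq:nkl}
2n_{kl}=\langle\la(x_{kl})-\mu_k-\mu_l,\al_i^\vee\rangle.
\end{equation}
Since $\Pi_z$ occurs once in $\Pi_y\bx\Pi_{s_i}$, we have $\langle A,A'\rangle\,C=(C^*\bx1)(1\bx C)C$. As in the second case we can choose $\mu_1,\mu_3,\mu_4$ such that $n_{13}=n_{34}=n_{14}=0$. Taking this matrix element gives
\[
\langle A,A'\rangle\,S(0,0,0)=\sum_{\mu_2}(-q_i)^{n_{24}}S(n_{12},n_{23},0)\,S(n_{23},0,n_{24})\,S(n_{12},n_{24},0).
\]
By \eqref{eq:nkl}, $n_{12}=n_{24}+a$ and $n_{23}=n_{24}+b$. All the $_3\varphi_2$-series equal $1$, and we find the second sum in \eqref{eq:J}.
\end{proof}

Now let $v=s_{i_n}\cdots s_{i_1}$ and $w=s_{j_1}\cdots s_{j_{n'}}$ be reduced, and consider $\Pi_v\bx\Pi_x\bx\Pi_w$. This is the general three-fold product, because translations can be moved to the middle factor.

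A \emph{diagram} is an array $y_{k,l}\in\widetilde W$, $0\leq k\leq n$, $0\leq l\leq n'$, such that every $y_{k-1,l}\to y_{k,l}$ is a left $i_k$-step and every $y_{k,l-1}\to y_{k,l}$ is a right $j_l$-step. We put $\ka_{k,l}=\la(y_{k,l})$. We call $(k,l)$ a \emph{Bessel cell} if $\bar y_{k-1,l-1}\al_{j_l}=-\al_{i_k}$, and then set
\begin{equation} \label{eq:abkl}
a_{k,l}=-\tfrac12\langle\ka_{k,l-1}+\ka_{k-1,l},\al_{i_k}^\vee\rangle,\qquad b_{k,l}=a_{k,l}+\tfrac12\langle\ka_{k-1,l-1}+\ka_{k,l},\al_{i_k}^\vee\rangle.
\end{equation}
The positions of the Bessel cells depend only on $\bar y_{0,0}$ and the two words.

\begin{thm} \label{thm:Racah}
Let $A\colon\Pi_z\to(\Pi_v\bx\Pi_x)\bx\Pi_w$ be given by a left $\mathbf i$-path followed by a right $\mathbf j$-path. Let $A'\colon\Pi_z\to\Pi_v\bx(\Pi_x\bx\Pi_w)$ be given by a right $\mathbf j$-path followed by a left $\mathbf i$-path. Then
\begin{equation} \label{eq:Racah}
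\langle A,A'\rangle=\sum_{(y_{k,l})}\ \prod_{\text{Bessel cells}}J(a_{k,l},b_{k,l};q_{i_k}),
\end{equation}
where the sum is over all diagrams with these four paths as boundary. The sum converges absolutely, and the matrix of coupling coefficients is tame.
\end{thm}
\begin{proof}
Consider a monotone staircase from $(0,0)$ to $(n,n')$. Its labelings by left and right steps from $x$ to $z$ give an orthonormal basis of $\Hom(\Pi_z,\Pi_v\bx\Pi_x\bx\Pi_w)$. The two extreme staircases give the bases $\{A\}$ and $\{A'\}$, and we pass from one to the other by crossing the cells one at a time.

The transition matrix for one cell is given by Lemma \ref{lem:cell}. In a Bessel cell, adding $\al_i$ to $\la(y)$ or to $\la(y')$ lowers both $a$ and $b$ by $1$. So this matrix is tame by \eqref{eq:Jbound}. The product of the $nn'$ matrices is \eqref{eq:Racah}.
\end{proof}

\begin{remark}
Let $v=\bar x=w=w_0$. The Bessel cells are those with $i_k=j_l^*$. Suppose that $i$ occurs $n_i$ times in $\mathbf i$, and $i^*$ occurs $n_i'$ times in $\mathbf j$. Then \eqref{eq:Racah} has $\sum_i n_in_i'$ factors and $\sum_i(n_i-1)(n_i'-1)$ summation variables. For $\SU(2)$ we recover the single $q$-Bessel function of \cite{Gr1}. For $\SU(3)$ and $\mathbf i=\mathbf j=(1,2,1)$ we get a product of four $q$-Bessel functions. For $\SU(n)$ and the standard words there are $\binom{n+1}{3}$ factors, which is the number of octahedra in \cite{DGGo}.
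\end{remark}

\section{Symmetries of the coupling coefficients} \label{sec:symmetry}

From now on all Weyl group elements are $w_0$. A \emph{labeling} of a simplex assigns to each oriented edge $kl$ an element $x_{kl}=t_{\la_{kl}}w_0$, with $x_{lk}=x_{kl}^{-1}$. We write $\Pi_{kl}=\Pi_{x_{kl}}$. Since $\la_{lk}=-w_0\la_{kl}$, the numbers $\phi(\la_e)$ and $(\rho,\la_e)$ do not depend on the orientation of the edge $e$.

Given weights $\mu=(\mu_k)$ at the vertices, put
\[
H_{kl}(\mu)=\Pi_{kl}(\mu_k,\mu_l)=H_{w_0}[\be_{kl}],\qquad \be_{kl}=x_{kl}\mu_l-\mu_k.
\]
We have $H_{kl}(\mu)=H_{lk}(\mu)$ by Lemma \ref{lem:reverse}, and
\begin{equation} \label{eq:phibeta}
\phi(\be_{kl})=\phi(\la_{kl}-\mu_k-\mu_l).
\end{equation}

\subsection{Triangles}
An intertwiner $c\colon\Pi_{13}\to\Pi_{12}\bx\Pi_{23}$ has components $c(\mu)$ in the finite dimensional Euclidean spaces $H_{12}(\mu)\otimes H_{23}(\mu)\otimes H_{13}(\mu)$. We define its \emph{kernel} by
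\[
\hat c(\mu)=\phi(\be_{13})^{-1}c(\mu).
\]
Let $\M_{123}$ be the Hilbert space of these kernels, with $\langle\hat c,\hat c'\rangle=\langle c,c'\rangle$. The tensor product in which $\hat c(\mu)$ lies does not depend on the numbering of the vertices, so we can compare different numberings.

\begin{prop} \label{prop:triangle}
The Hilbert space $\M_{123}$ does not depend on the numbering of the vertices. The transition matrix between any two path bases, for any numberings and any reduced words, is tame.
\end{prop}
\begin{proof}
A right $j$-step $x\to y$ with $\bar x=\bar y=w_0$ can be reversed. Let $\xi\in H_{w_0s_j}$ be homogeneous. The two isometries have the matrix elements
\[
\xi\otimes e_r\mapsto(-q_j)^rS(m,n,r)\,(\xi\otimes e_m)\otimes e_n,\qquad
\xi\otimes e_m\mapsto(-q_j)^mS(r,n,m)\,(\xi\otimes e_r)\otimes e_n,
\]
subject to the same conditions on the weights. Since $S$ is symmetric, the second is $(-q_j)^{m-r}$ times the first. This factor equals $\phi(\be-\be')$, where $\be$ and $\be'$ are the degrees of $\xi\otimes e_m$ and $\xi\otimes e_r$.

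Now take a right path, and fix a vector $e_{n_1}\otimes\cdots\otimes e_{n_N}\in H_{23}(\mu)$. The corresponding component of the isometry is a product of $N$ finite matrices. Reversing the path transposes this product, and the factors $\phi(\be-\be')$ telescope to $\phi(\be_{12}-\be_{13})$. So the right basis for the numbering $123$ and the word $\mathbf j$ consists of the same kernels as the right basis for $132$ and the reversed word. Evaluation at $\mu$ is continuous, so $\M_{123}=\M_{132}$ as Hilbert spaces. Left paths give $\M_{123}=\M_{213}$ in the same way. This proves the first statement.

By Lemma \ref{lem:reverse} and the symmetry of $S$, a left basis for $123$ is a right basis for $321$. So every path basis is attached to one side of the triangle, the side along which its word is written. Two bases attached to different sides are a left and a right basis for one numbering. Write $\Pi_{12}\bx\Pi_{23}=\Pi_{w_0}\bx\Pi_x\bx\Pi_{w_0}$ with $x$ a translation. The left and the right path starting at $x$ are unique, so Theorem \ref{thm:Racah} gives the transition matrix between the two bases, and it is tame. Two bases on the same side can be compared through a basis on another side.
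\end{proof}

A \emph{gauge transformation} assigns a weight $g_k\in P$ to each vertex. It replaces $x_{kl}$ by $t_{g_k}x_{kl}t_{-g_l}$, and $\hat c(\mu)$ by $\hat c(\mu-g)$. We regard a path basis as a basis of the orthogonal sum of the spaces $\M_{123}$ over all labelings. By the observation after Proposition \ref{prop:CG}, the gauge group $P^3$ permutes each path basis. Explicitly, if $x_{23}=w_0$ and $g_2=w_0g_3$, a right path changes by
\begin{equation} \label{eq:gauge}
\la(y_l)\mapsto\la(y_l)+g_1-w_0s_{j_l}\cdots s_{j_1}g_2,\qquad 0\leq l\leq N.
\end{equation}
The action is \emph{free}. Indeed, if \eqref{eq:gauge} fixes the path, then $g_2$ is fixed by all simple reflections, and so $g=0$.

Each path basis contains a \emph{trivial} vector, for which all translation parts vanish. The diagram with all $\ka_{k,l}=0$ shows that at $q=0$ the transition matrices map trivial vectors to trivial vectors.

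\subsection{Tetrahedra}
For a labeled tetrahedron with intertwiners $c_{123},c_{134},c_{124},c_{234}$ on its faces, define
\begin{equation} \label{eq:T}
F=\big\langle(c_{123}\bx1)c_{134},\,(1\bx c_{234})c_{124}\big\rangle,\qquad \TT=\phi(\la_{13}+\la_{24})^{-1}F.
\end{equation}
We regard $\TT=\TT_{1234}$ as a multilinear form in the four kernels. By Theorem \ref{thm:Racah} and Proposition \ref{prop:triangle}, $F$ is a tame orthogonal matrix for every choice of path bases. It is gauge invariant, so a gauge transformation multiplies $\TT$ by $\phi(g_1+\cdots+g_4)^{-1}$.

\begin{thm} \label{thm:symmetry}
The form $\TT$ does not depend on the numbering of the vertices. It satisfies the Biedenharn--Elliott identity
\begin{equation} \label{eq:pentagon}
\sum_{c_{135}}\TT_{1235}\TT_{1345}=\sum_{\la_{24}}\phi(\la_{24})^2\sum_{c_{124},\,c_{234},\,c_{245}}\TT_{1234}\TT_{1245}\TT_{2345},
\end{equation}
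where the $c$'s run through path bases. The sums converge absolutely.
\end{thm}
\begin{proof}
We have $F=\langle c_{134},c\rangle$ with $c=(c_{123}^*\bx1)(1\bx c_{234})c_{124}$. A matrix element of $c$ is an inner product of two vectors in $\Pi_{12}\bx\Pi_{23}\bx\Pi_{34}$. It is therefore an absolutely convergent sum over $\mu_2$. In terms of kernels,
\[
\hat c(\mu_1,\mu_3,\mu_4)=\sum_{\mu_2\in P}\phi(\be_{13}+\be_{24})\,\hat c_{123}(\mu)\,\hat c_{234}(\mu)\,\hat c_{124}(\mu),
\]
where the product is contracted over $H_{12}(\mu)$, $H_{23}(\mu)$ and $H_{24}(\mu)$. With \eqref{eq:phibeta}, and the inner product extended bilinearly to complex scalars, this gives
\[
\TT=\Big\langle\hat c_{134},\ \sum_{\mu_2\in P}\phi(\mu_1+\mu_2+\mu_3+\mu_4)^{-1}\,\hat c_{123}\,\hat c_{234}\,\hat c_{124}\Big\rangle.
\]
By Proposition \ref{prop:triangle} this expression is invariant under permutations of $\{1,3,4\}$. Starting instead from $F=\langle c_{124},(1\bx c_{234}^*)(c_{123}\bx1)c_{134}\rangle$, we get a sum over $\mu_3$ that is invariant under permutations of $\{1,2,4\}$. These permutations generate $S_4$.

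Each triangulation of the pentagon $12345$ gives an orthonormal basis of $\Hom(\Pi_{15},\Pi_{12}\bx\Pi_{23}\bx\Pi_{34}\bx\Pi_{45})$. Changing the diagonal in a quadrilateral has transition matrix $F$. We can pass from the diagonals $\{13,14\}$ to $\{25,35\}$ through the quadrilaterals $1345,1235$, or through $1234,1245,2345$. Equating the two products and using \eqref{eq:T} gives \eqref{eq:pentagon}.
\end{proof}

Fix a path basis for each face. A \emph{state} $\s$ of the tetrahedron is a labeling together with a basis vector for each face. It is trivial if the four vectors are trivial. An \emph{angle structure} on the tetrahedron assigns positive numbers $\te_1,\te_2,\te_3$ with sum $1$ to the three pairs of opposite edges. These are dihedral angles in units of $\pi$, and we write $\te_e$ for the angle at $e$. The quantity
\[
\tau_\te(\s)=|q|^{\sum_e\te_e(\rho,\la_e)}\,|\TT(\s)|
\]
is gauge invariant, and is defined for complex $0<|q|<1$. The following is proved in the appendix.

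\begin{prop} \label{prop:summable}
For every angle structure $\te$ and every $q_0<1$, the sum of $\tau_\te(\s)$ over all states modulo $P^4$ is bounded for $0<|q|\leq q_0$. As $q\to0$, $\TT$ tends to $1$ on the trivial state, and $\tau_\te$ tends to $0$ on every state outside its orbit.
\end{prop}

\section{The 3D index} \label{sec:index}

Let $M$ be the interior of a compact orientable $3$-manifold whose boundary consists of $h\geq1$ tori. It is not known whether every hyperbolic $M$ has a triangulation by nondegenerate ideal tetrahedra, so we work with polyhedra.

\subsection{The state sum}
A \emph{decomposition} $\D$ of $M$ consists of finitely many convex polytopes, the cells, with their faces glued in pairs, such that removing the vertices gives $M$. Each cell is triangulated without new vertices. The two triangulations of a glued face may differ.

An edge in the interior of a face is called a \emph{diagonal}, and the diagonals on the two sides of a face are kept apart. All other edges are called \emph{proper}, and are identified according to the gluing. A \emph{strict angle structure} on $\D$ is an angle structure on each tetrahedron, such that the angles add up to $2$ at each proper edge and to $1$ at each diagonal.

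Choose a path basis for each triangle of each cell. A \emph{state} $\s$ of $\D$ is a labeling of all edges together with a basis vector for each of these triangles. Number the vertices of a glued face $f$ cyclically by $1,\ldots,n$. Composing the intertwiners on either side of $f$ gives two vectors
\[
\s_f,\s_f'\in\Hom(\Pi_{1n},\Pi_{12}\bx\cdots\bx\Pi_{n-1,n}).
\]
The matrix $\langle\s_f,\s_f'\rangle$ is a product of changes of path basis and changes of diagonal. Changing a diagonal $e$ to $e'$ has the matrix $\phi(\la_e+\la_{e'})\TT$. Hence $\langle\s_f,\s'_f\rangle$ is tame, and by Theorem \ref{thm:symmetry} it does not depend on the numbering.

The gauge group $P^h$, with one weight for each cusp, acts freely on the states. We define
\begin{equation} \label{eq:index}
I_K(\D)=\sum_{\s\bmod P^h}\ \prod_{e\text{ proper}}\phi(\la_e)^2\prod_{e\text{ diagonal}}\phi(\la_e)\prod_{T}\TT(\s|_T)\prod_f\langle\s_f,\s_f'\rangle,
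\end{equation}
where $T$ runs through the tetrahedra. For an ideal triangulation we can use the same basis on both sides of each face, and then \eqref{eq:index} is simply
\[
I_K(\D)=\sum_{\s\bmod P^h}\ \prod_e\phi(\la_e)^2\prod_T\TT(\s|_T).
\]
The summand of \eqref{eq:index} is gauge invariant. Indeed, a weight $g$ at one cusp multiplies it by $\phi(g)^{2v+v'-n}$, where $v$, $v'$ and $n$ count the ends of proper edges, the ends of diagonals and the corners of tetrahedra at that cusp. The exponent is twice the Euler characteristic of a torus.

\begin{thm} \label{thm:index}
Let $K$ be any compact, connected, simply connected Lie group.
\begin{enumerate}[(i)]
\item If $\D$ admits a strict angle structure, then \eqref{eq:index} converges absolutely for $|q|<1$. It does not depend on the path bases, it is holomorphic in the unit disc, and $I_K(\D)\in1+q\Z[[q]]$.
\item Two ideal triangulations that admit strict angle structures and differ by a $2$--$3$ move have the same $I_K$.
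\item For a decomposition of a hyperbolic manifold into convex ideal polyhedra, $I_K$ is the same for all choices of regular triangulations of the cells.
\end{enumerate}
\end{thm}

In (iii) we view a cell as a polytope in the Klein model. A triangulation is regular if it is the projection of the lower convex hull of a lift of the vertices.

\begin{proof}
(i) By the conditions on the angle sums, the modulus of the summand equals
\[
\prod_T\tau_\te(\s|_T)\prod_f|\langle\s_f,\s_f'\rangle|.
\]
Fix the $P^4$-orbit of each $\s|_T$. The gauge action on the basis of a triangle is free. So the state of each cell is then determined up to a gauge transformation at the vertices of that cell. Modulo $P^h$, these gauge transformations are determined by their differences across the glued faces. Using freeness again, the sum of $|\langle\s_f,\s_f'\rangle|$ over the differences at $f$ is at most an absolute row sum of a tame matrix. Hence the absolute sum in \eqref{eq:index} is at most a constant times $\prod_T\sum\tau_\te$. By Proposition \ref{prop:summable} it is bounded for $0<|q|\leq q_0$. The same estimate allows us to insert transition matrices on the triangles, so by orthogonality the sum does not depend on the bases.

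Each summand is an element of $\Z[[q]]$ times $\phi(\Lambda)$, where
\[
\Lambda=2\sum_{e\text{ proper}}\la_e+\sum_{e\text{ diagonal}}\la_e-\sum_T(\la_{13}+\la_{24}).
\]
We claim that $\phi(\Lambda)\in\pm q^{\Z}$. Let $p$ be either of the forms $\langle\cdot,2\rho^\vee\rangle$ and $(2\rho,\cdot)$. It is integral on $P$ and even on $Q$, and we must show that $p(\Lambda)$ is even. Call $e$ odd if $p(\la_e)$ is odd. In a state $\la_{12}+\la_{23}-\la_{13}\in Q$ for every triangle, so a triangle has zero or two odd edges. Call it marked in the second case.

For a tetrahedron, $p(\la_{13}+\la_{24})$ has the parity of the number of marked faces. So the sum over $T$ has the parity of the number of marked triangles on the boundaries of the cells. On one side of a face this number equals the number of odd diagonals plus half the number of odd sides. Each face has two sides, and the claim follows.

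Thus each summand is a Laurent series with integer coefficients. It is bounded near $0$, so it lies in $\Z[[q]]$. By Vitali's theorem $I_K(\D)$ is holomorphic and lies in $\Z[[q]]$. By Proposition \ref{prop:summable}, a state contributes at $q=0$ only if it is gauge equivalent to the trivial state on each cell. At $q=0$ the face matrices are gauge equivariant permutations that preserve the trivial vectors. So only the orbit of the globally trivial state contributes, and it gives $1$.

(ii) Fix the state outside the bipyramid and on its boundary, and sum over the interior first. This is allowed by (i). By Theorem \ref{thm:symmetry} we may number the five vertices so that the interior edge is $24$. The two inner sums then agree by \eqref{eq:pentagon}.

(iii) The dihedral angles give a strict angle structure for every choice of triangulations. Any two regular triangulations of a polytope are connected through regular triangulations by modifications along circuits \cite[Chapter 7]{GKZ}. The vertices of a cell lie on a sphere. So a circuit consists either of five points spanning a bipyramid, or of four coplanar points spanning a convex quadrilateral. The first case is a $2$--$3$ move, which is treated as in (ii).

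In the second case a diagonal $e$ of the quadrilateral is replaced by the other diagonal $e'$. This happens in one pyramid over the quadrilateral if it lies in a face, and in two pyramids otherwise. Fix the state on the four triangular sides of such a pyramid. Let $v_e$ be $\phi(\la_e)$ times the contraction of the weights $\TT$ of its two tetrahedra containing $e$, and define $v_{e'}$ likewise. These are functions of the state of the base. They are absolutely summable by Proposition \ref{prop:summable}, since the angles of the pyramid at the diagonal add up to $1$. Identity \eqref{eq:pentagon}, with $24=e'$, says that
\[
v_e=Fv_{e'},
\]
where $F=\phi(\la_e+\la_{e'})\TT$ is the change of diagonal in the base. If the quadrilateral lies in a face $f$, then $F$ is absorbed in $\langle\s_f,\s_f'\rangle$. Otherwise $e$ is proper and has weight $\phi(\la_e)^2$. The two pyramids then contribute the pairing of their vectors $v_e$, and this is unchanged because $F$ is orthogonal.
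\end{proof}

\subsection{The invariant}
Let $M$ be complete hyperbolic of finite volume. Cusp neighbourhoods of equal volume determine a canonical decomposition of $M$ into convex ideal polyhedra \cite{EP}. By Mostow--Prasad rigidity it depends only on the homeomorphism type of $M$. Theorem \ref{thm:index} now gives the following.

\begin{cor} \label{cor:invariant}
Let $I_K(M)$ be the sum \eqref{eq:index} for the Epstein--Penner decomposition of $M$, with any regular triangulations of its cells. For every $K$ this is a topological invariant of the cusped hyperbolic $3$-manifold $M$. It lies in $1+q\Z[[q]]$ and converges for $|q|<1$.
\end{cor}

\begin{remark}
By Theorem \ref{thm:Racah} and the proof of Proposition \ref{prop:triangle}, $I_K(M)$ is an explicit lattice sum of products of Hahn-Exton $q$-Bessel functions. For $K=\SU(2)$ the spaces $\M_{123}$ have dimension at most one, and $\TT$ is the symmetric tetrahedral index $J_\Delta$ of \cite{GHRS} in base $q^2$. If $M$ is a knot complement in $S^3$, the parity conditions on the triangles force $\la_e=k_e\al_1$ with $k_e\in\Z$. For an ideal triangulation \eqref{eq:index} then becomes $\sum_k q^{2\sum_e k_e}\prod_T J_\Delta$, with $k$ taken modulo constants. This is the 3D index at zero charge, in base $q^2$.
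\end{remark}

\appendix
\section{Proof of Proposition \ref{prop:summable}}

Put
\[
\si_1=(\rho,\la_{12}+\la_{34}),\qquad \si_2=(\rho,\la_{13}+\la_{24}),\qquad \si_3=(\rho,\la_{14}+\la_{23}),
\]
and number the angles accordingly. Then
\begin{equation} \label{eq:tau}
\tau_\te(\s)=|q|^{\te_1(\si_1-\si_2)+\te_3(\si_3-\si_2)}\,|F(\s)|.
\end{equation}

\subsection{Reduction to small $\te_1$}
The transition matrices between path bases are tame and gauge equivariant, and they preserve the labels. The gauge action is free. So a change of bases alters the sum by a bounded factor at most. The identities of Section \ref{sec:symmetry} extend to complex $q$ by analytic continuation.

Hence the set of angle structures for which the sum is bounded does not depend on the bases. It is invariant under permutations of the angles by Theorem \ref{thm:symmetry}, and it is convex by H\"older's inequality. It therefore suffices to treat a fixed $\te_3\in(0,1)$ and all sufficiently small $\te_1>0$. Indeed, the permutations of such points come arbitrarily close to all three vertices of the triangle of angle structures.

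\subsection{The sum over diagrams}
We use left $\mathbf i$-bases on the faces $123$ and $124$, and right $\mathbf j$-bases on $134$ and $234$. Every orbit contains a state with $x_{12}=x_{34}=w_0$, and then $F$ is given by \eqref{eq:Racah}. Write $i_l'=j_l^*$. A diagram is now an array of weights with
\[
\ka_{k,l}-\ka_{k-1,l}\in\Z\al_{i_k},\qquad \ka_{k,l}-\ka_{k,l-1}\in\Z\al_{i'_l}.
\]
Its corners are $\ka_{0,0}=\la_{23}$, $\ka_{N,0}=\la_{13}$, $\ka_{0,N}=\la_{24}$ and $\ka_{N,N}=\la_{14}$. The diagrams form a lattice, on which $a_{k,l}$ and $b_{k,l}$ are linear forms. By \eqref{eq:gauge} and its left version, the remaining gauge transformations add the diagrams
\begin{equation} \label{eq:pure}
\ka_{k,l}=s_{i_k}\cdots s_{i_1}g+s_{i'_l}\cdots s_{i'_1}g',\qquad g,g'\in P.
\end{equation}

The second difference $\ka_{k,l}-\ka_{k-1,l}-\ka_{k,l-1}+\ka_{k-1,l-1}$ lies in $\Z\al_{i_k}\cap\Z\al_{i'_l}$. It equals $b_{k,l}\al_{i_k}$ in a Bessel cell, and vanishes elsewhere. Summing over all cells gives
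\begin{equation} \label{eq:sigma3}
\si_3-\si_2=\sum d_{i_k}b_{k,l}.
\end{equation}
Here and below unmarked sums are over the Bessel cells.

Next consider a diagram with all $b_{k,l}=0$. Then $\ka_{k,l}=g_k+g_l'$ for weights $g_k$ and $g_l'$, with
\[
g_k=s_{i_k}g_{k-1}+A_k\al_{i_k},\qquad A_k=\tfrac12\langle g_k+g_{k-1},\al_{i_k}^\vee\rangle\in\Z,
\]
and similarly for $g_l'$ and $A_l'$. By \eqref{eq:abkl}, $a_{k,l}=-A_k-A_l'$. Solving the recursion and using $w_0\rho=-\rho$, we obtain
\begin{equation} \label{eq:hk}
(\rho,g_0+g_N)=\sum_{k=1}^Nh_kA_k,\qquad h_k=(\rho,s_{i_N}\cdots s_{i_{k+1}}\al_{i_k}).
\end{equation}
The numbers $h_k$ are positive, because the word is reduced. Applying \eqref{eq:hk} to the constant sequence $g_k=\omega_i$, a fundamental weight, we find
\[
\sum_{k\,:\,i_k=i}h_k=2(\rho,\omega_i).
\]
The same holds for the numbers $h_l'$ of the word $\mathbf i'$. So the positive numbers
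\[
p_{k,l}=\frac{h_kh_l'}{2(\rho,\omega_{i_k})},\qquad i_k=i_l',
\]
have sum $h_k$ for fixed $k$, and sum $h_l'$ for fixed $l$. Since $\si_1=0$ and $\si_2=(\rho,g_0+g_N+g_0'+g_N')$, it follows that $\si_1-\si_2=\sum p_{k,l}a_{k,l}$ whenever all $b_{k,l}$ vanish. By linear algebra there are real constants $r_{k,l}$ such that, for all diagrams,
\begin{equation} \label{eq:sigma1}
\si_1-\si_2=\sum(p_{k,l}a_{k,l}+r_{k,l}b_{k,l}).
\end{equation}

Suppose that all $a_{k,l}$ vanish as well. Every index occurs in both words, so $A_k=-A_l'$ depends only on $i_k=i_l'$. Hence there is a weight $\eta$ with $A_k=\langle\eta,\al_{i_k}^\vee\rangle$ for all $k$. Replacing $g_k,g_l'$ by $g_k-\eta,g_l'+\eta$ makes all $A_k$ and $A_l'$ zero, so the diagram has the form \eqref{eq:pure}. Thus a diagram is determined modulo gauge by the integers $a_{k,l}$ and $b_{k,l}$.

Now insert \eqref{eq:Racah}, \eqref{eq:Jbound}, \eqref{eq:sigma3} and \eqref{eq:sigma1} in \eqref{eq:tau}. Dropping the indices, each Bessel cell contributes at most a constant times $|q|$ to the power
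\[
d\max(0,-a,-b)+\te_1p\,a+(\te_3d+\te_1r)\,b.
\]
For small $\te_1>0$ the coefficients of $a$ and $b$ are positive, and their sum is less than $d$. So this exponent is at least $\varepsilon(|a|+|b|)$ for some $\varepsilon>0$. If there are $B$ Bessel cells, we conclude that
\begin{equation} \label{eq:final}
\sum_{\s\bmod P^4}\tau_\te(\s)\leq c^B\Big(\sum_{a,b\in\Z}|q|^{\varepsilon(|a|+|b|)}\Big)^B.
\end{equation}
This proves the first statement.

\subsection{The limit $q\to0$}
For $\te$ as in \eqref{eq:final}, the total contribution of the diagrams that are not of the form \eqref{eq:pure} tends to $0$. The zero diagram contributes $\prod J(0,0;q_{i_k})$, which tends to $1$. This proves the second statement for this $\te$. It carries over to all path bases, since the transition matrices are tame and preserve the trivial vectors at $q=0$.

Finally, let $\s$ lie outside the trivial orbit, with $\TT(\s)$ not identically zero. As $q\to0$, $\tau_\te(\s)$ is asymptotic to a constant times $|q|^{v(\te)}$, where $v$ is affine in $\te$. By the first statement $v\geq0$ on the open triangle of angle structures, and we have just seen that $v>0$ at one point. So $v>0$ on the whole open triangle. \qed

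\end{document}
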